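\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\G{\Gamma}
\def\F{\mathcal F}
\def\RR{\mathcal R}
\def\HH{\mathcal H}
\def\Diff{{\rm{Diff}}}
\def\SL{{\rm{SL}}}
\def\EL{{\rm{EL}}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Simple Kazhdan groups of diffeomorphisms]{Commuting isometries and simple Kazhdan groups of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct infinite simple groups with Kazhdan's property (T) that act faithfully by $C^\infty$ diffeomorphisms on closed manifolds. Thus a Kazhdan group can act smoothly and minimally on a closed manifold without having any non-trivial finite-dimensional representation. The manifold can be taken to be a product of $2$-spheres.

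More generally, if $Y$ is a closed connected manifold, then every countable subgroup of $\Diff_0^\infty(Y)$ embeds in a simple Kazhdan subgroup of $\Diff_0^\infty((Y\times S^2)^m)$ for all sufficiently large $m$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the extent to which Kazhdan's property (T) restricts the smooth actions of a discrete group on a closed manifold. Lattices in simple Lie groups of higher rank have property (T), and the Zimmer programme predicts that their smooth actions are governed by their linear representations (see \cite{Zi}, \cite{Fi}, \cite{BFH}). A basic problem is to decide how much of this picture follows from property (T) alone. In its weakest form, the problem is this.

\smallskip
{\em Must an infinite Kazhdan group of $C^\infty$ diffeomorphisms of a closed manifold have a linear representation with infinite image?}
\smallskip

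On the circle the answer is yes, because Navas \cite{Na} proved that there are no such groups. In higher dimensions there are actions of linear Kazhdan groups on homogeneous spaces, and actions built from these. There are also non-linear examples: ${\rm{Aut}}(F_n)$ acts on ${\rm{SU}}(2)^n$, and it has property (T) if $n\ge 5$ \cite{KNO}, \cite{KKN}. But ${\rm{Aut}}(F_n)$ maps onto ${\rm{GL}}(n,\Z)$, and to our knowledge every example in the literature has an infinite linear quotient. We shall prove that the answer in general is no.

\begin{theorem}\label{t:main}
If $m$ is sufficiently large, then there is an infinite, finitely generated, simple group with property {\rm{(T)}} that acts faithfully and minimally by $C^\infty$ diffeomorphisms on $(S^2)^m$.
\end{theorem}

\begin{corollary}\label{c:linear}
There is an infinite Kazhdan group of $C^\infty$ diffeomorphisms of a closed manifold that has no non-trivial finite-dimensional representation over any field.
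\end{corollary}

The construction allows one to prescribe a subgroup. We write $\Diff_0(M)$ for the group of $C^\infty$ diffeomorphisms of $M$ that are smoothly isotopic to the identity.

\begin{theorem}\label{t:embed}
Let $Y$ be a closed connected smooth manifold (possibly a point) and let $\G_0<\Diff_0(Y)$ be a countable group. For all sufficiently large $m$, there is a finitely generated simple group
$$G<\Diff_0\big((Y\times S^2)^m\big)$$
that has property {\rm{(T)}}, acts minimally, and contains the copy of $\G_0$ that acts on the first factor $Y$.
\end{theorem}

So, if the manifold is allowed to vary, the subgroups of Kazhdan groups in $\Diff_0$ are subject to no constraint beyond countability and the existence of a faithful action by such diffeomorphisms.

One step of the proof is related to an idea that Bridson \cite{Br}, building on work of Gersten \cite{Ge}, used to study actions of ${\rm{Aut}}(F_n)$ on CAT$(0)$ spaces. There one finds commuting elements $t$ and $\alpha$ for which the relations of the group force $t$, $t\alpha^p$ and $t\alpha^q$ to have the same translation length. Euclidean geometry does not allow this unless $\alpha$ is elliptic. We use a quantitative statement in a similar spirit (Lemma \ref{l:cube}): if all the subproducts of $k$ commuting isometries move a point a bounded distance, then so do the first $\sqrt k$ powers of one of them. Our groups are arranged so that an arbitrary word of length $p$ in the generators of a large subgroup is carried out, on an open set, by the $p$-th power of such an isometry. This forces the subgroup belonging to $m-3$ of the factors to have a fixed point near the basepoint in any action on a Hilbert space. A short calculation then promotes this to property (T) for the whole group. That calculation uses the decomposition of a Laplacian over the edges of a complete graph, which comes from the work of Kaluba, Kielak and Nowak \cite{KKN}.

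The closest earlier result is the theorem of Fournier-Facio, Sauer and Schesler \cite{FSS} that the higher Brin--Thompson groups $nV$ have property (T). These are simple groups that act on products of Cantor sets, and \cite{FSS} also proceeds by first letting the number of factors become large. The groups $nV$ contain every finite group, so they cannot act non-trivially on any closed manifold \cite{MS}. Our proof does not use the results of \cite{FSS}.

The dimensions that we obtain are large, and our actions do not preserve a volume form. We do not settle the volume-preserving version of the question above.

\section{Commuting isometries and property (T)}

We refer to \cite{BH} for CAT$(0)$ spaces and to \cite{BHV} for property (T). Hilbert spaces are real. If a group of isometries of a Hilbert space has an orbit in the ball of radius $K$ about a point $o$, then it fixes a point of that ball, namely the circumcentre of the orbit.

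The following lemma, like the Flat Torus Theorem in the argument of \cite{Br}, constrains commuting isometries. Its proof is a simple equivariant case of the martingale argument with which Eskenazis, Mendel and Naor \cite{EMN} established the sharp metric cotype inequality for CAT$(0)$ spaces.

\begin{lemma}\label{l:cube}
Let $h_1,\dots,h_k$ be commuting isometries of a {\rm{CAT}}$(0)$ space, and write $h_I=\prod_{j\in I}h_j$. Suppose that $d(o,h_Io)\le K$ for all $I\subset\{1,\dots,k\}$. Then there exists $j$ such that $d(o,h_j^p\,o)\le 4K$ for all integers $0\le p\le\sqrt k$.
\end{lemma}

\begin{proof}
Let $x_0=o$ and let $x_j$ be the midpoint of $[x_{j-1},h_jx_{j-1}]$. Then $x_j$ lies in the convex hull of $\{h_Io\mid I\subset\{1,\dots,j\}\}$, so $d(o,x_j)\le K$.

Let $a_j$ be the mean of $d(o,h_Ix_j)^2$ over all $I\subset\{j+1,\dots,k\}$. The point $h_Ix_j$ is the midpoint of $[h_Ix_{j-1},\,h_Ih_jx_{j-1}]$, so the CAT$(0)$ inequality for midpoints gives
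$$a_j\le a_{j-1}-\tfrac14\,d(x_{j-1},h_jx_{j-1})^2 .$$
Since $a_0\le K^2$ and $a_k\ge0$, for some $j$ we have $d(x_{j-1},h_jx_{j-1})\le 2K/\sqrt k$. For this $j$,
$$d(o,h_j^p\,o)\le 2\,d(o,x_{j-1})+p\,d(x_{j-1},h_jx_{j-1})\le 4K.\qedhere$$
\end{proof}

\begin{lemma}\label{l:pyth}
Let $g_1,\dots,g_k$ be commuting isometries of a Hilbert space, each of which fixes a point within distance $K$ of $o$. Then they have a common fixed point within distance $K\sqrt k$ of $o$.
\end{lemma}

\begin{proof}
Let $E_j$ be the set of points fixed by $g_1,\dots,g_j$. Suppose that $E_{j-1}$ is non-empty. It is a closed affine subspace, and the orthogonal projection $Q$ onto it commutes with $g_j$. If $x$ is fixed by $g_j$ and $d(o,x)\le K$, then $Qx\in E_j$ and $d(Qo,Qx)\le K$. By Pythagoras, $d(o,E_j)^2\le d(o,E_{j-1})^2+K^2$.
\end{proof}

We need two facts about property (T). For a ring $R$, let $\EL_3(R)$ be the group generated by the elementary matrices $e_{\mu\nu}(t)$ with $t\in R$. It is generated by the $e_{\mu\nu}(t)$ with $t$ in any set of ring generators that contains $1$. The following theorem is due to Shalom and Vaserstein (see \cite{Sh2}); it is also a special case of the main theorem of \cite{EJ}.

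\begin{theorem}\label{t:SV}
If $R$ is a finitely generated commutative ring with $1$, then $\EL_3(R)$ has property {\rm{(T)}}.
\end{theorem}

\begin{remark}\label{r:uniform}
Let $E$ be a Kazhdan group with a finite generating set. There is a constant $C$ such that, in any isometric action of $E$ on a Hilbert space, a point that is moved at most $1$ by each generator is moved at most $C$ by every element. For otherwise a direct sum of rescaled actions would have unbounded orbits.
\end{remark}

The second fact is Shalom's theorem \cite{Sh1} that a finitely generated group without property (T) has an orthogonal representation $\pi$ with non-zero reduced first cohomology. Recall that a cocycle is a map with $b(gh)=b(g)+\pi(g)b(h)$.

\begin{theorem}\label{t:harm}
Let $G$ be generated by a finite symmetric family $S$ (repetitions are allowed). If $G$ does not have property {\rm{(T)}}, then there is a non-zero cocycle $b$ for an orthogonal representation of $G$ such that $\sum_{s\in S}b(s)=0$.
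\end{theorem}

Indeed the cocycles form a Hilbert space with $\|b\|^2=\sum_S\|b(s)\|^2$, and the condition $\sum_S b(s)=0$ says that $b$ is orthogonal to the coboundaries.

\section{Simple groups generated by copies of $\SL(3,\Z[\frac12])$}\label{s:one}

{\em Conventions:} Groups act on the left and $[a,b]=aba^{-1}b^{-1}$. Supports are closed. A {\em ball} in a manifold is a smoothly embedded closed ball of full dimension. From now on $Y$ and $\G_0$ are as in Theorem \ref{t:embed}, and
$$X=Y\times S^2.$$
We regard $\G_0$ as a subgroup of $\Diff_0(X)$. Functions on $S^2$ and subsets of $S^2$ are identified with their pullbacks to $X$.

\smallskip

View $S^2$ as the space of rays in $\R^3$. Then $\SL(3,\R)$ acts faithfully on $S^2$, and hence on $X$. Let $\Lambda=\SL(3,\Z[\frac12])=\EL_3(\Z[\frac12])$. This group is perfect, it is dense in $\SL(3,\R)$, and it is generated by its intersection with any neighbourhood of the identity.

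Identify the open upper hemisphere with $\R^2$ by means of the rays through $(v_1,v_2,1)$. Every similarity $v\mapsto 8^kv+a$, with $k\in\Z$ and $a\in\Z[\frac12]^2$, is induced by an element of $\Lambda$. The flow $\eta(t)=e_{13}(t)$ translates $\R^2$ by $(t,0)$. Put $\tau=\eta(1)$. The normal closure of $\tau$ in $\Lambda$ contains every $e_{\mu\nu}(1)$, hence every elementary matrix, so it is $\Lambda$. Let $B_0\subset B\subset\R^2$ be the closed discs of radii $1/4$ and $1/3$ about the origin. The discs $\tau^aB$, $a\in\Z$, are disjoint.

Fix a ball $O\subset Y\times B_0$ small enough for $\bigcup_{0\le t\le1}\eta(t)O$ to lie in a ball $O'\subset X$. Fix also two non-commuting elements $c,c'\in\Diff_0(X)$ supported in $O$. They will be used in Section \ref{s:simple}.

We shall use three theorems about the closed connected manifold $X$. First, $\Diff_0(X)$ is generated by elements supported in the members of any given open cover \cite{Ba}. Secondly, it is simple \cite{Th}, \cite{Ba}. Thirdly, each of its countable subsets lies in a finitely generated subgroup (Le Roux and Mann, \cite{LM} Theorem 1.2). We also use the following well-known observation, which goes back to Higman \cite{Hi} and Epstein \cite{Ep}.

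\begin{lemma}\label{l:higman}
Let $N$ be a normal subgroup of a group $G$ of homeomorphisms. Suppose that $nU\cap U=\emptyset$, where $n\in N$ and $U$ is open. If $a,b\in G$ are supported in $U$, then $[a,b]\in N$.
\end{lemma}

\begin{proof}
The element $na^{-1}n^{-1}$ commutes with $a$ and $b$, so $[a,b]=[[a,n],b]$.
\end{proof}

\begin{proposition}\label{p:Gamma}
There is a finite set $D\subset\Diff_0(X)$, containing $1$, $c$ and $c'$, such that $\G=\langle d\Lambda d^{-1}\mid d\in D\rangle$ has the following properties.
\begin{enumerate}
\item $\G$ contains $\G_0$.
\item Any ball in $X$ can be moved into any non-empty open set by an element of $\G$.
\item $\G$ is simple.
\end{enumerate}
\end{proposition}

\begin{proof}
The commutators $[a,b]$, where $a,b\in\Diff_0(X)$ are supported in a common ball, generate a non-trivial normal subgroup of $\Diff_0(X)$. So we can write $\tau$ as a finite product $\prod[a_i,b_i]$ of them. Choose a finitely generated subgroup of $\Diff_0(X)$ that contains $\G_0$, the $a_i$ and $b_i$, and a countable dense subset of $\Diff_0(X)$. By simplicity, each of its generators is a product of conjugates of $\tau^{\pm1}$. Hence it lies in $\G$ for a suitable finite set $D\supset\{1,c,c'\}$. This gives (1). It also gives (2), because $\Diff_0(X)$ has that property and $\G$ is dense.

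Give $X$ a Riemannian metric whose injectivity radius exceeds $4$. Call a diffeomorphism {\em small} if it is supported in an open metric ball of radius $1$. Write each $d\in D$ as a product $u_k\cdots u_1$ of small elements of $\Diff_0(X)$, and enlarge $D$ by adding the partial products $u_i\cdots u_1$.

We claim that $\G$ is now generated by $\Lambda$ together with the small elements of $\G$. Suppose that $d,ud\in D$ with $u$ small. For $\lambda\in\Lambda$ we have
$$(ud)\lambda(ud)^{-1}=[u,\,d\lambda d^{-1}]\cdot d\lambda d^{-1}.$$
Thus the commutator lies in $\G$, and it is small if $\lambda$ is close to the identity. Such $\lambda$ generate $\Lambda$, so the claim follows by induction along the partial products.

Let $N\neq1$ be a normal subgroup of $\G$. By (2) and Lemma \ref{l:higman}, $N$ contains $[a,b]$ whenever $a,b\in\G$ are supported in a common ball. In particular $\tau\in N$, so $\Lambda\subset N$. Two small elements either have disjoint supports or are supported in a common ball, so they commute modulo $N$. Therefore $\G/N$ is abelian. But $\G$ is generated by perfect groups, so $N=\G$.
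\end{proof}

\section{The groups $G_m$}

\subsection{A finite set of functions}\label{s:functions}

Choose a smooth function $\chi:S^2\to[0,1]$ that is supported in $B$ and equals $1$ on $B_0$. Since $\Lambda$ is dense in $\SL(3,\R)$, there are $\lambda_1,\dots,\lambda_r\in\Lambda$ such that the interiors of the discs $\lambda_\alpha B_0$ cover $S^2$. Choose a smooth partition of unity $\rho_1,\dots,\rho_r$ with $\supp\rho_\alpha\subset\lambda_\alpha B_0$. Put $\sigma_\beta=\rho_1+\dots+\rho_\beta$, so that $\sigma_0=0$ and $\sigma_r=1$, and let
$$\Phi=\{\chi\cdot(\sigma_\beta\circ\lambda_\alpha)\mid 1\le\alpha\le r,\ 0\le\beta\le r\}.$$
The members of $\Phi$ are supported in $B$, and $\chi\in\Phi$. For $\phi\in\Phi$, $a\in\Z$ and a finite set $I\subset\Z$, define
$$\phi_a=\phi\circ\tau^{-a},\qquad \phi_I=\sum_{a\in I}\phi_a .$$
We call the functions $\phi_I$ {\em patterns}.

There are only countably many patterns, so they can all be stored in one smooth function. This device is familiar from the study of distortion in diffeomorphism groups \cite{CF}, \cite{Av}, \cite{LM}.

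\begin{lemma}\label{l:store}
There is a function $F\in C^\infty(S^2)$ such that every pattern can be written as
$$\big(2^kF\cdot(\chi\circ\kappa^{-1})\big)\circ\kappa'$$
with $k\ge0$ and $\kappa,\kappa'\in\Lambda$.
\end{lemma}

\begin{proof}
List the patterns as $u_1,u_2,\dots$. Let $\kappa_n\in\Lambda$ induce the similarity $v\mapsto 8^{-n}v+(2^{-n},0)$. The discs $\kappa_nB$ are disjoint and lie in a bounded subset of $\R^2$. Choose a similarity $\kappa_n'\in\Lambda$ that maps $\supp u_n$ into $\kappa_nB_0$. Choose $k_n\ge 0$ so that $2^{-k_n}u_n\circ(\kappa'_n)^{-1}$ has $C^n$-norm at most $2^{-n}$, and let $F$ be the sum of these functions. Then $F$ is smooth with compact support in $\R^2$, and $F\cdot(\chi\circ\kappa_n^{-1})$ is its $n$-th summand.
\end{proof}

Choose a finite smooth partition of unity $\Omega$ on $X$ whose members are supported in balls. We require that one member $\omega$ equals $1$ on a non-empty open set $V$. Let $\F\subset C^\infty(X)$ be the finite set consisting of
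$$\{1,\ \tfrac12,\ F,\ \rho_1,\dots,\rho_r\}\cup\Phi\cup\Omega$$
and the negatives of these functions. Let $R$ be the subring of $C^\infty(X)$ generated by $\F$.

\subsection{Gates}

Let $\Theta$ be the finite set of flows $t\mapsto d\,e_{\mu\nu}(t)\,d^{-1}$ on $X$, with $d\in D$. Let $m\ge2$ and write points of $X^m$ as $x=(x_1,\dots,x_m)$. For $\gamma\in\G$, we write $\gamma^{(i)}$ for the action of $\gamma$ on the $i$-th factor.

If $\theta\in\Theta$ and $f\in C^\infty(X^m)$ does not depend on $x_i$, then we define $\theta^{(i)}[f]\in\Diff_0(X^m)$ by
$$x_i\mapsto\theta(f(x))\,x_i,\qquad x_j\mapsto x_j\quad(j\ne i).$$
The assignment $f\mapsto\theta^{(i)}[f]$ is a homomorphism from the additive group of such functions. The commutator relations among elementary matrices provide, for each $\theta\in\Theta$, flows $\theta',\theta''\in\Theta$ such that for all $f,f'$ independent of $x_i$,
\begin{equation}\label{e:product}
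\theta^{(i)}[ff']=\big[\,\theta'^{(i)}[f],\ \theta''^{(i)}[f']\,\big].
\end{equation}
And if $j\neq i$, then
\begin{equation}\label{e:conj}
\theta^{(i)}[f\circ\gamma^{(j)}]=(\gamma^{(j)})^{-1}\,\theta^{(i)}[f]\,\gamma^{(j)} .
\end{equation}

A {\em gate} on the pair $\{i,j\}$, where $i\neq j$, is an element $\theta^{(i)}[f(x_j)]$ with $\theta\in\Theta$ and $f\in\F$. We regard the gates as a family indexed by the quadruples $(\theta,i,j,f)$. This family is symmetric, since $\F=-\F$. There are $\ell=2|\Theta||\F|$ gates on each pair, and gates on disjoint pairs commute.

\smallskip

{\em We define $G_m<\Diff_0(X^m)$ to be the group generated by the gates.}

\smallskip

For $2\le n\le m$ we identify $G_n$ with the subgroup of $G_m$ generated by the gates on pairs in $\{1,\dots,n\}$. Note that $D$ and $\F$ do not depend on $m$.

Let $\RR_i\subset C^\infty(X^m)$ be the ring generated by the functions $f(\gamma x_j)$ with $f\in\F$, $\gamma\in\G$ and $j\ne i$.

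\begin{lemma}\label{l:contains}
$G_m$ contains $\G^m$, and it contains $\theta^{(i)}[f]$ for all $\theta\in\Theta$ and $f\in\RR_i$.
\end{lemma}

\begin{proof}
Consider the functions $f$, independent of $x_i$, such that $\theta^{(i)}[f]\in G_m$ for every $\theta\in\Theta$. By \eqref{e:product} they form a ring. This ring contains $\Z[\frac12]$, so $\G^{(i)}\subset G_m$. As this holds for every $i$, \eqref{e:conj} shows that the ring is invariant under $\G^{(j)}$ for $j\neq i$. Hence it contains $\RR_i$.
\end{proof}

\section{The groups $G_m$ are simple}\label{s:simple}

\begin{proposition}\label{p:simple}
$G_m$ is simple for all $m\ge2$.
\end{proposition}

\begin{proof}
Let $N\ne1$ be a normal subgroup. A non-trivial element of $N$ moves some product of non-empty open sets off itself, and any product of balls can be moved into that set by $\G^m$. So by Lemma \ref{l:higman}, $N$ contains $[a,a']$ whenever $a,a'\in G_m$ are supported in a common product of balls.

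Recall the elements $c,c'\in D$, which are supported in $O$. For $0\le t\le1$, the diffeomorphisms $[c,\eta(t)]$ and $[c',\eta(t)]$ are supported in the ball $O'$. When $t=1$ they belong to $\G$ and agree on $O$ with $c$ and $c'$, so their commutator $\gamma_0\in\G$ is non-trivial. Let $f=\omega(x_2)\cdots\omega(x_m)$ and put
$$a=(c\eta c^{-1})^{(1)}[f]\ \eta^{(1)}[-f],\qquad a'=(c'\eta c'^{-1})^{(1)}[f]\ \eta^{(1)}[-f].$$
These elements of $G_m$ are supported in $O'\times(\supp\omega)^{m-1}$, so $[a,a']\in N$. This commutator preserves the coordinates $x_2,\dots,x_m$, and when these all lie in $V$ it acts on $x_1$ as $\gamma_0$.

Since $\G$ is simple, $e_{12}(1)$ is a product of conjugates of $\gamma_0^{\pm1}$ in $\G$. The corresponding product of $\G^{(1)}$-conjugates of $[a,a']^{\pm1}$ is an element $n\in N$ that preserves $x_2,\dots,x_m$ and acts on $x_1$ as $e_{12}(1)$ when they all lie in $V$. If $h\in\RR_1$ is supported in $X\times V^{m-1}$, then
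$$\eta^{(1)}[h]=\big[\,n,\ e_{23}^{(1)}[h]\,\big]\in N .$$

The additive group $J=\{h\in\RR_1\mid\eta^{(1)}[h]\in N\}$ is invariant under $\G^{(2)}\times\dots\times\G^{(m)}$. By Proposition \ref{p:Gamma}(2), each product $\omega_2(x_2)\cdots\omega_m(x_m)$ with $\omega_j\in\Omega$ has a translate supported in $X\times V^{m-1}$, so it lies in $J$. The sum of these products is $1$. Thus $\tau^{(1)}\in N$, and hence $\G^{(1)}\subset N$.

Taking $f=1$ in \eqref{e:product}, we see that $N$ contains $\theta^{(1)}[h]$ for all $\theta\in\Theta$ and $h\in\RR_1$. The same argument applies to each factor, so $N$ contains every gate.
\end{proof}

\section{Elements that cannot move the basepoint far}

In this section and the next, $m\ge5$ and $G_m$ acts by isometries on a Hilbert space $\HH$ with a basepoint $o$ that is moved a distance at most $1$ by each gate.

\smallskip

\noindent{\em Notation:} We write $|g|=d(o,go)$. Thus $|gh|\le|g|+|h|$ and $|g^{-1}|=|g|$. The constants implied by the symbol $O(\cdot)$ depend only on the choices made in Sections \ref{s:one} and \ref{s:functions}. In particular, they do not depend on $m$, on the action, or on the elements and patterns being considered.

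\begin{lemma}\label{l:bounded}
\begin{enumerate}
\item $|\lambda^{(i)}|=O(1)$ for all $\lambda\in\Lambda$ and all $i$.
\item Suppose that each of $f_1,f_2,f_3$ is either an element of $R$ or a pattern, and that $j_1,j_2,j_3\ne i$. Then for all $\theta\in\Theta$,
$$\big|\,\theta^{(i)}[f_1(x_{j_1})f_2(x_{j_2})f_3(x_{j_3})]\,\big|=O(1).$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $d\in D$ and $j\neq i$ there is a homomorphism $\EL_3(R)\to G_m$ under which a matrix $A$ acts by $x_i\mapsto dA(x_j)d^{-1}x_i$. It sends the generators $e_{\mu\nu}(f)$, $f\in\F$, to gates. By Theorem \ref{t:SV} and Remark \ref{r:uniform}, $|g|=O(1)$ for all $g$ in its image. Taking $d=1$ gives (1).

For $f\in\RR_i$ put $\delta(f)=\max_{\theta\in\Theta}|\theta^{(i)}[f]|$. We have just seen that $\delta(f(x_j))=O(1)$ if $f\in R$. From \eqref{e:product}, \eqref{e:conj} and (1) we have
$$\delta(ff')\le2\delta(f)+2\delta(f'),\qquad\delta(f\circ\lambda^{(j)})\le\delta(f)+O(1)\quad(\lambda\in\Lambda).$$
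Since $2^kF$ and $\chi$ belong to $R$, Lemma \ref{l:store} shows that $\delta(u(x_j))=O(1)$ for every pattern $u$. Two more applications of the first inequality give (2).
\end{proof}

If $s=\theta^{(i)}[f(x_j)]$ is a gate of $G_n$ and $u$ is a function of $x_{n+1},\dots,x_m$, then we write
$$s[u]=\theta^{(i)}[f(x_j)\,u].$$
This diffeomorphism preserves $x_{n+1},\dots,x_m$. It agrees with $s$ where $u=1$ and with the identity where $u=0$.

\begin{lemma}\label{l:batch}
Let $2\le n<m$. Suppose that to each gate $s$ of $G_n$ we assign a function $u_s$ which is a product of one or two patterns, evaluated at coordinates among $x_{n+1},\dots,x_m$. If the $u_s$ have disjoint supports, then the elements $s[u_s]$ commute and
$$\Big|\prod_s s[u_s]\Big|=O(m).$$
\end{lemma}

\begin{proof}
The elements commute because their supports are disjoint. Integer multiples of elements of $\F$ lie in $R$, so by Lemma \ref{l:bounded} every power of $s[u_s]$ moves $o$ a distance $O(1)$. Hence $s[u_s]$ has a fixed point within $O(1)$ of $o$. There are $\ell\binom n2=O(m^2)$ gates, so by Lemma \ref{l:pyth} there is a common fixed point within $O(m)$ of $o$.
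\end{proof}

\section{A fixed point for $G_{m-3}$}

We give names to the last three indices:
$$q=m-2,\qquad y=m-1,\qquad z=m .$$
The point of the next proposition is that the bound does not depend on the length of $w$.

\begin{proposition}\label{p:simulate}
For every $w\in G_{m-2}$ there exists $\hat w\in G_m$, with $|\hat w|=O(m)$, that agrees with $w$ on
$$W=\{x\in X^m\mid x_y\in B_0,\ x_z\in B_0\}.$$
\end{proposition}

\begin{proof}
Write $w=s_{p-1}\cdots s_1s_0$, where $p\ge 1$ and the $s_a$ are gates of $G_{m-2}$. For $1\le j\le p^2$ define
$$h_j=\eta^{(y)}[\chi_j(x_z)]\cdot\prod_{a=0}^{p-1}s_a\big[\chi_a(x_y)\chi_j(x_z)\big]\ \in G_m.$$
Each $h_j$ preserves $x_z$ and is supported where $x_z\in\tau^jB$. Hence the $h_j$ commute.

For a gate $s$ of $G_{m-2}$, let $A(s)=\{a\mid s_a=s\}$. For $I\subset\{1,\dots,p^2\}$ we have
$$\prod_{j\in I}h_j=\eta^{(y)}[\chi_I(x_z)]\cdot\prod_s s\big[\chi_{A(s)}(x_y)\chi_I(x_z)\big],$$
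as one sees by fixing the value of $x_z$. The sets $A(s)$ are disjoint. So by Lemmas \ref{l:bounded} and \ref{l:batch}, each of these products moves $o$ a distance $O(m)$. Lemma \ref{l:cube}, with $k=p^2$, now provides an index $j$ such that
$$|h_j^p|=O(m).$$

Suppose that $x_z\in\tau^jB_0$ and $x_y\in\tau^aB_0$, where $0\le a<p$. Then $h_j$ applies $s_a$ to the first $m-2$ coordinates of $x$ and replaces $x_y$ by $\tau x_y$. So if $x_z\in\tau^jB_0$ and $x_y\in B_0$, then $h_j^p$ applies $w$ to the first $m-2$ coordinates and replaces $x_y$ by $\tau^px_y$. Therefore
$$\hat w=(\tau^{-p})^{(y)}\,(\tau^{-j})^{(z)}\,h_j^p\,(\tau^{j})^{(z)}$$
agrees with $w$ on $W$, and $|\hat w|=O(m)$ by Lemma \ref{l:bounded}(1).
\end{proof}

\begin{corollary}\label{c:class}
Let $t=\tau^{(q)}$. Then $|wtw^{-1}|=O(m)$ for all $w\in G_{m-2}$.
\end{corollary}

\begin{proof}
The element $t$ is the product of the $r^2$ elements
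$$t_{\alpha\beta}=\eta^{(q)}[\rho_\alpha(x_y)\rho_\beta(x_z)],$$
and $|t_{\alpha\beta}|=O(1)$. Put $\lambda=\lambda_\alpha^{(y)}\lambda_\beta^{(z)}$. Then $t_{\alpha\beta}$ is supported in $\lambda W$. Since $\lambda$ commutes with $w$, the element $g=\lambda\hat w\lambda^{-1}$ agrees with $w$ on $\lambda W$. Hence $wt_{\alpha\beta}w^{-1}=gt_{\alpha\beta}g^{-1}$, and $|g|=O(m)$.
\end{proof}

To pass from a conjugacy class to a subgroup we use an identity in wreath products, of the kind exploited by Burago, Ivanov and Polterovich \cite{BIP}.

\begin{proposition}\label{p:fix}
$G_{m-3}$ fixes a point within distance $O(m)$ of $o$.
\end{proposition}

\begin{proof}
It suffices to prove that $|g|=O(m)$ for all $g\in G_{m-3}$. Fix an expression $g=s_p\cdots s_1$ as a word in the gates of $G_{m-3}$. For a function $u$ on $S^2$ and $0\le a\le p$, put
$$g_a[u]=s_a[u(x_q)]\cdots s_1[u(x_q)],\qquad g[u]=g_p[u].$$
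Thus $g_0[u]=1$, $g[0]=1$ and $g[1]=g$.

We first show that $|g[\phi]|=O(m)$ for $\phi\in\Phi$. With $t=\tau^{(q)}$ we have $t\,g_a[\phi_b]\,t^{-1}=g_a[\phi_{b+1}]$. Define
$$w=\prod_{a=0}^{p-1}g_a[\phi_a],\qquad v=\prod_{a=1}^{p}s_a[\phi_a(x_q)].$$
In each product the factors have disjoint supports. By Lemma \ref{l:contains}, $w\in G_{m-2}$. If we collect the factors of $v$ that involve the same gate, then Lemma \ref{l:batch} applies and gives $|v|=O(m)$. Now
$$v\cdot twt^{-1}=\prod_{a=1}^{p}s_a[\phi_a(x_q)]\,g_{a-1}[\phi_a]=\prod_{a=1}^{p}g_a[\phi_a]=g[\phi_p]\,w .$$
Consequently
$$g[\phi]=t^{-p}\,g[\phi_p]\,t^p=t^{-p}\cdot v\cdot t\cdot(wt^{-1}w^{-1})\cdot t^{p}.$$
So $|g[\phi]|=O(m)$, by Corollary \ref{c:class} and Lemma \ref{l:bounded}(1).

Since $\sigma_0=0$ and $\sigma_r=1$, the element $g$ is the product of the $r$ elements $g[\sigma_\alpha]\,g[\sigma_{\alpha-1}]^{-1}$, taken in order of decreasing $\alpha$. Let $\chi'=\chi\circ\lambda_\alpha^{-1}$. Then
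$$g[\sigma_\alpha]\,g[\sigma_{\alpha-1}]^{-1}=g[\chi'\sigma_\alpha]\,g[\chi'\sigma_{\alpha-1}]^{-1}.$$
Indeed both sides preserve $x_q$. Where $\rho_\alpha(x_q)\ne0$ we have $\chi'(x_q)=1$, and where $\rho_\alpha(x_q)=0$ both sides are the identity. Finally, $g[\chi'\sigma_\beta]$ is the conjugate by $\lambda_\alpha^{(q)}$ of $g[\phi]$, where $\phi=\chi\cdot(\sigma_\beta\circ\lambda_\alpha)\in\Phi$. Thus $g$ is a product of $2r$ elements, each of which moves $o$ a distance $O(m)$.
\end{proof}

\section{$G_m$ has property (T) if $m$ is large}

We need an inequality for commuting elements. It is the counterpart for cocycles of the positivity of the ``opposite'' terms in \cite{KKN}.

\begin{lemma}\label{l:op}
Let $b$ be a cocycle for an orthogonal representation $\pi$ of a group. If $s$ and $s'$ commute, then
$$\big\langle b(s)+b(s^{-1}),\ b(s')+b(s'^{-1})\big\rangle\ge0 .$$
\end{lemma}

\begin{proof}
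Put $T=1-\pi(s)$ and $T'=1-\pi(s')$. Then $b(s)+b(s^{-1})=T^*b(s)$, and likewise for $s'$. The relation $b(ss')=b(s's)$ says that $T'b(s)=Tb(s')$. Since $T'$ commutes with $T^*$,
$$\langle T^*b(s),\,T'^*b(s')\rangle=\langle T'b(s),\,Tb(s')\rangle=\|T'b(s)\|^2.\qedhere$$
\end{proof}

\begin{theorem}\label{t:T}
If $m$ is sufficiently large, then $G_m$ has property {\rm{(T)}}.
\end{theorem}

\begin{proof}
Suppose that $m\ge5$ and that $G_m$ does not have property (T). By Theorem \ref{t:harm} there is a non-zero cocycle $b$, for an orthogonal representation $\pi$ on a Hilbert space $\HH$, whose sum over the gates is zero.

Permutations of the factors of $X^m$ induce automorphisms of $G_m$ that permute the gates. We replace $b$ by the direct sum of its compositions with these $m!$ automorphisms. Its sum over the gates is still zero, and now the norms $\|b(g)\|$ are invariant under permutations of the factors. So are the inner products, because
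$$2\langle b(g),b(h)\rangle=\|b(g)\|^2+\|b(h)\|^2-\|b(g^{-1}h)\|^2 .$$
Rescale $b$ so that the maximum of $\|b(s)\|$ over the gates is $1$. Writing $S_e$ for the family of gates on the pair $e$, we have by symmetry
\begin{equation}\label{e:energy}
\sum_{s\in S_e}\|b(s)\|^2\ge1\quad\text{for every pair }e .
\end{equation}

Put $b_e=\sum_{s\in S_e}b(s)$ and $v_i=\sum_{e\ni i}b_e$. Then $\|b_e\|\le\ell$ and $\sum_eb_e=0$. If $e$ and $e'$ are disjoint, then $\langle b_e,b_{e'}\rangle\ge0$ by Lemma \ref{l:op}. Summing over ordered pairs $(e,e')$, we obtain
\begin{align*}
\sum_i\|v_i\|^2&=\sum_i\|v_i\|^2-\Big\|\sum_eb_e\Big\|^2=\sum_{e,e'}\big(|e\cap e'|-1\big)\langle b_e,b_{e'}\rangle\\
&\le\sum_e\|b_e\|^2\le\ell^2\binom m2 .
\end{align*}
The $v_i$ all have the same norm, so $\|v_i\|\le\ell\sqrt m$.

Let $\mathcal E$ be the set of pairs in $\{1,\dots,m-3\}$. As $\sum_eb_e=0$,
$$\sum_{e\in\mathcal E}b_e=-v_q-v_y-v_z+b_{\{q,y\}}+b_{\{q,z\}}+b_{\{y,z\}},$$
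and therefore
\begin{equation}\label{e:small}
\Big\|\sum_{e\in\mathcal E}b_e\Big\|=O(\sqrt m).
\end{equation}

We apply Proposition \ref{p:fix} to the action $g.\xi=\pi(g)\xi+b(g)$, with $o=0$. It provides $\xi\in\HH$ with $\|\xi\|=O(m)$ such that $b(s)=\xi-\pi(s)\xi$ for all $s\in G_{m-3}$. For such $s$ we have $\|b(s)\|^2=2\langle b(s),\xi\rangle$. By \eqref{e:energy} and \eqref{e:small},
$$\binom{m-3}2\le\sum_{e\in\mathcal E}\sum_{s\in S_e}\|b(s)\|^2=2\Big\langle\sum_{e\in\mathcal E}b_e,\ \xi\Big\rangle=O(m^{3/2}).$$
The implied constant is independent of $m$, so this bounds $m$.
\end{proof}

\section{Kazhdan groups that act smoothly but not linearly}

\noindent{\em Proof of Theorems \ref{t:main} and \ref{t:embed}.} The group $G_m<\Diff_0(X^m)$ is generated by finitely many gates. It is simple by Proposition \ref{p:simple}, and for large $m$ it has property (T) by Theorem \ref{t:T}. By Lemma \ref{l:contains} it contains $\G^m$. Hence it is infinite, it contains the required copy of $\G_0$, and it acts minimally, by Proposition \ref{p:Gamma}. Theorem \ref{t:main} is the case in which $Y$ is a point. \qed

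\medskip

\noindent{\em Proof of Corollary \ref{c:linear}.} A non-trivial representation of the simple group in Theorem \ref{t:main} would be faithful. But a finitely generated linear group is residually finite, by Mal'cev's theorem, and an infinite simple group is not. \qed

\medskip

For an explicit instance of Theorem \ref{t:embed}, take $Y=S^1$ and let $\G_0$ be Thompson's group $T$, which Ghys and Sergiescu \cite{GS} realised in $\Diff_0(S^1)$. By Navas's theorem, no Kazhdan group of smooth diffeomorphisms of the circle contains $T$. But for large $m$, the action of $T$ on the first circle in $(S^1\times S^2)^m$ extends to a smooth action of a simple Kazhdan group.

\begin{remark}
$G_m$ preserves no probability measure on $X^m$, since $\Lambda$ preserves none on $S^2$. Our argument depends on this compressibility. It enters through Lemma \ref{l:store}, which allows the $p^2$ commuting elements in Proposition \ref{p:simulate} to be placed side by side at a cost independent of $p$. We do not know whether there is an infinite simple Kazhdan group of volume-preserving diffeomorphisms of a closed manifold.
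\end{remark}

\begin{thebibliography}{99}

\bibitem{Av} A.~Avila, {\em Distortion elements in ${\rm{Diff}}^\infty(\R/\Z)$}, arXiv:0808.2334.

\bibitem{Ba} A.~Banyaga, {\em The structure of classical diffeomorphism groups}, Kluwer, Dordrecht, 1997.

\bibitem{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, {\em Kazhdan's property {\rm{(T)}}}, Cambridge Univ. Press, 2008.

\bibitem{Br} M.~R.~Bridson, {\em The rhombic dodecahedron and semisimple actions of ${\rm{Aut}}(F_n)$ on {\rm{CAT}}$(0)$ spaces}, Fund. Math. {\bf 214} (2011).

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, {\em Metric spaces of non-positive curvature}, Springer, Berlin, 1999.

\bibitem{BFH} A.~Brown, D.~Fisher and S.~Hurtado, {\em Zimmer's conjecture: subexponential growth, measure rigidity, and strong property {\rm{(T)}}}, Ann. of Math. {\bf 196} (2022).

\bibitem{BIP} D.~Burago, S.~Ivanov and L.~Polterovich, {\em Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. {\bf 52} (2008).

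\bibitem{CF} D.~Calegari and M.~Freedman, {\em Distortion in transformation groups}, with an appendix by Y.~de Cornulier, Geom. Topol. {\bf 10} (2006).

\bibitem{Ep} D.~B.~A.~Epstein, {\em The simplicity of certain groups of homeomorphisms}, Compositio Math. {\bf 22} (1970).

\bibitem{EJ} M.~Ershov and A.~Jaikin-Zapirain, {\em Property {\rm{(T)}} for noncommutative universal lattices}, Invent. Math. {\bf 179} (2010).

\bibitem{EMN} A.~Eskenazis, M.~Mendel and A.~Naor, {\em Nonpositive curvature is not coarsely universal}, Invent. Math. {\bf 217} (2019).

\bibitem{Fi} D.~Fisher, {\em Groups acting on manifolds: around the Zimmer program}, in ``Geometry, rigidity, and group actions'', Univ. Chicago Press, 2011.

\bibitem{FSS} F.~Fournier-Facio, R.~Sauer and E.~Schesler, {\em Higher Brin--Thompson groups are Kazhdan}, arXiv:2610.09524.

\bibitem{Ge} S.~M.~Gersten, {\em The automorphism group of a free group is not a {\rm{CAT}}$(0)$ group}, Proc. Amer. Math. Soc. {\bf 121} (1994).

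\bibitem{GS} \'E.~Ghys and V.~Sergiescu, {\em Sur un groupe remarquable de diff\'eomorphismes du cercle}, Comment. Math. Helv. {\bf 62} (1987).

\bibitem{Hi} G.~Higman, {\em On infinite simple permutation groups}, Publ. Math. Debrecen {\bf 3} (1954).

\bibitem{KKN} M.~Kaluba, D.~Kielak and P.~W.~Nowak, {\em On property {\rm{(T)}} for ${\rm{Aut}}(F_n)$ and ${\rm{SL}}_n(\Z)$}, Ann. of Math. {\bf 193} (2021).

\bibitem{KNO} M.~Kaluba, P.~W.~Nowak and N.~Ozawa, {\em ${\rm{Aut}}(\mathbb F_5)$ has property {\rm{(T)}}}, Math. Ann. {\bf 375} (2019).

\bibitem{LM} F.~Le Roux and K.~Mann, {\em Strong distortion in transformation groups}, Bull. London Math. Soc. {\bf 50} (2018); arXiv:1610.06720.

\bibitem{MS} L.~N.~Mann and J.~C.~Su, {\em Actions of elementary $p$-groups on manifolds}, Trans. Amer. Math. Soc. {\bf 106} (1963).

\bibitem{Na} A.~Navas, {\em Actions de groupes de Kazhdan sur le cercle}, Ann. Sci. \'Ecole Norm. Sup. {\bf 35} (2002).

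\bibitem{Sh1} Y.~Shalom, {\em Rigidity of commensurators and irreducible lattices}, Invent. Math. {\bf 141} (2000).

\bibitem{Sh2} Y.~Shalom, {\em The algebraization of Kazhdan's property {\rm{(T)}}}, Proceedings of the ICM (Madrid, 2006), Vol.~II.

\bibitem{Th} W.~Thurston, {\em Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. {\bf 80} (1974).

\bibitem{Zi} R.~J.~Zimmer, {\em Kazhdan groups acting on compact manifolds}, Invent. Math. {\bf 75} (1984).

\end{thebibliography}

\end{document}
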